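\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newenvironment{txteq}
 {\begin{equation}\begin{minipage}[c]{0.85\textwidth}\em}
 {\end{minipage}\end{equation}\ignorespacesafterend}

\newcommand{\N}{\mathbb N}
\newcommand{\RZ}{\mathbb R/\mathbb Z}
\newcommand{\sm}{\smallsetminus}
\newcommand{\sub}{\subseteq}
\newcommand{\es}{\emptyset}
\newcommand{\ol}{\overline}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Aut}{\textnormal{Aut}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\def\td{tree-decom\-po\-si\-tion}

\title{Canonical tree-decompositions\\ into unbreakable parts and rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

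\begin{document}
\maketitle

\begin{abstract}\noindent
Carmesin, Diestel, Hundertmark and Stein proved that every finite graph has an automorphism-invariant \td\ of adhesion at most~$k$ that distinguishes its $k$-blocks. We show that this decomposition can be chosen so that each part has at most $200k^2$ vertices, or loses at most $r^2$ vertices to any separation of order $r\le k$, or is a ring of order at most~$k$. Rings generalize the cycles in Tutte's theorem for $k=2$. No connectivity is assumed, and the quadratic dependence is best possible.

There is also a single invariant decomposition that does this for all $k$ at once, with circular decompositions of width at most $4k^2$ in place of rings. For finite vertex-transitive graphs we obtain a quadratic isoperimetric bound suggested by DeVos and Mohar.
\end{abstract}

\section{Introduction}\label{sec_intro}

Tutte's decomposition~\cite{Tutte} of a 2-connected graph has two virtues. It is canonical, so the automorphisms of the graph act on it. And it leaves nothing unexplained: each of its torsos is either 3-connected or a cycle. For separations of larger order, either virtue can be had on its own.

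Canonical decompositions for all $k$ were found by Carmesin, Diestel, Hundertmark and Stein~\cite{CDHS}. They proved that every finite graph $G$ has an $\Aut(G)$-invariant \td\ of adhesion at most~$k$ that efficiently distinguishes its $k$-blocks, and another that distinguishes its robust blocks for all $k$ at once. These theorems were later extended to tangles~\cite{CDHH16,DHL}, and Carmesin and Gollin~\cite{CG} showed that all the separable $k$-blocks can be made to appear as parts. The remaining parts of such a decomposition, however, may be large and have very low connectivity.

If one gives up invariance, then every part can be made highly connected. The $k$-lean version~\cite{CDHH14} of a theorem of Thomas~\cite{Thomas} provides a \td\ of adhesion at most $k$ in which no separation of order $r\le k$ has more than $r$ vertices of the same part on both its sides. Parts with a property of this kind are known as \emph{unbreakable}~\cite{CLPPS}. Erde~\cite{Erde} and Albrechtsen~\cite{Albrechtsen} showed how to refine the canonical decompositions until their parts are small or fit a tangle closely, again at the cost of invariance.

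Long cycles show that an invariant decomposition cannot always have unbreakable parts, so one has to ask what else can get in the way. Carmesin and Kurkofka~\cite{CK} answered this for 3-connected graphs and $k=3$, and Kurkofka and Planken~\cite{KP} did so for 4-connected graphs and $k=4$, using separators that may contain edges. For their isomorphism test, Lokshtanov, Pilipczuk, Pilipczuk and Saurabh~\cite{LPPS} constructed a canonical substitute for an unbreakable decomposition, whose parameters are computable functions of~$k$ and whose exceptional parts are handled algorithmically. Closest to the present paper is the recent work of Bourneuf, Carmesin, Kurkofka and Planken~\cite{BCKP}. Given a graph in which no separation of order less than $k$ splits off more than $q$ vertices, they display all the separations of order at most~$k$ by a cactus, up to an error of $2^{(q+k)^{O(1)}}$ vertices. Their theorem does not assert invariance, and it reaches other graphs by recursion on minors.

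We shall not try to display all separations. Instead we show, for all graphs and all~$k$, that cyclic structures are the only obstruction to an invariant decomposition into unbreakable parts, and we determine the order of magnitude of the bound. Where the lean decompositions achieve~$r$, invariant ones achieve~$r^2$.

Let us make this precise. Our terminology follows~\cite{Diestel} and~\cite{CDHS}. A \emph{$k$-block} of $G$ is a maximal set of more than $k$ vertices that lies in one side of every separation of order at most~$k$.\footnote{This is the convention of~\cite{CDHS}. Later papers call such a set a $(k+1)$-block.} It orients each of these separations towards that side, as a tangle of order $k+1$ does. It is \emph{separable} if it is a part of some \td\ of adhesion at most~$k$. A separation \emph{distinguishes} two blocks or tangles if they orient it in opposite ways. It does so \emph{efficiently} if no separation of smaller order distinguishes them. A \td\ does so if one of the separations induced by its edges does.

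A \td\ $(T,\cV)$ is \emph{invariant} under a group $\Gamma$ acting on $G$ if $\Gamma$ acts on $T$ so that $V_{gt}=gV_t$ for all $g$ and~$t$. We write $\Gamma_t$ for the stabilizer of a node~$t$, and $H_t$ for its \emph{torso}, the graph obtained from $G[V_t]$ by making the adhesion sets at $t$ complete. Call a set $X$ of vertices \emph{$k$-cohesive} in $G$ if every separation $(A,B)$ of $G$ of order at most $k$ satisfies
$$\min\{|A\cap X|,\,|B\cap X|\}\ \le\ |A\cap B|^2 .$$

A \emph{circular decomposition} of a part $V_t$ consists of an action of $\Gamma_t$ by isometries on the circle~$\RZ$ and non-empty closed connected sets $\alpha(v)\sub\RZ$, one for every $v\in V_t$, such that
\begin{itemize}\itemsep0pt
\item $\alpha(gv)=g\alpha(v)$ for all $g\in\Gamma_t$ and $v\in V_t$;
\item $\alpha(u)$ meets $\alpha(v)$ whenever $uv$ is an edge of~$H_t$.
\end{itemize}
Its \emph{width} is the largest number of vertices whose sets share a point. It makes $V_t$ a \emph{ring of order $z+2w$}, where $w\ge1$, if $z$ of the sets $\alpha(v)$ are the whole circle, the others are arcs with lengths in $(0,\frac14]$, and all but finitely many points lie in exactly $w$ of these arcs. The width of a ring is at most its order. The torso of a ring of order~2 is a subgraph of a cycle, and that of a ring of order~3 is a subgraph of a wheel.

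\begin{thm1}
For every integer $k\ge0$, every finite graph $G$ has an $\Aut(G)$-invariant \td\ of adhesion at most~$k$ that efficiently distinguishes all its $k$-blocks and tangles of order $k+1$, has every separable $k$-block as a part, and in which every part
\begin{enumerate}[\rm (i)]\itemsep0pt
\item has at most $200k^2$ vertices, or
\item is $k$-cohesive in~$G$, or
\item is a ring of order at most~$k$.
\end{enumerate}
\end{thm1}

Powers of cycles show that (iii) is needed. Toroidal grids show that the square in the definition of `cohesive' cannot be reduced by a factor of~8, whatever functions of $k$ we allow in~(i) and for the adhesion.

The second theorem of~\cite{CDHS} can be strengthened similarly, with a less exact description of the cyclic parts. Robustness, which is known to be necessary here~\cite{CDHS}, is recalled in Section~\ref{sec_dec}.

\begin{thm2}
Every finite graph $G$ has an $\Aut(G)$-invariant \td\ that efficiently distinguishes all its distinguishable tangles and robust blocks and in which, for all $k\ge0$ simultaneously, every part
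\begin{enumerate}[\rm (i)]\itemsep0pt
\item has at most $200k^2$ vertices, or
\item is $k$-cohesive in~$G$, or
\item has a circular decomposition of width at most~$4k^2$.
\end{enumerate}
\end{thm2}

Unlike the constructions in~\cite{CDHS}, ours involve choices, which are made so as to respect the group. Fixing them for one graph in each isomorphism class gives decompositions that commute with all isomorphisms.

Section~\ref{sec_nested} provides some tools for working in torsos. In Section~\ref{sec_core} we prove that every invariant tangle has a cohesive invariant `core'. This is where the quadratic bound comes from. In Section~\ref{sec_ring} we study the first order at which such a core can be split evenly, and find either invariant nested separations or a ring. Section~\ref{sec_dec} combines these steps into proofs of Theorems 1 and~2. Section~\ref{sec_ex} contains the examples, together with consequences for graphs of small tree-width and for vertex-transitive graphs.

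\section{Separations and torsos}\label{sec_nested}

Throughout, $G=(V,E)$ is a finite graph and $\Gamma$ is a finite group acting on $G$ by automorphisms, not necessarily faithfully. The word `invariant' refers to~$\Gamma$.

A \emph{separation} is a pair $(A,B)$ with $G[A]\cup G[B]=G$, and its \emph{order} is $|A\cap B|$. Two separations $(A,B)$ and $(C,D)$ have a \emph{meet} $(A\cap C,B\cup D)$ and a \emph{join} $(A\cup C,B\cap D)$. Counting vertices shows the following.
\begin{txteq}\label{corner}
The orders of the meet and the join sum to $|A\cap B|+|C\cap D|$.
\end{txteq}
For $C\sub V$ let $N(C)$ be the set of neighbours of $C$ outside~$C$, and put $N[C]:=C\cup N(C)$. Applying \eqref{corner} to $(N[C],V\sm C)$ and to either orientation of $(N[D],V\sm D)$ gives
\begin{align}
|N(C\cap D)|+|N(C\cup D)|&\le|N(C)|+|N(D)|,\label{submod}\\
|N(C\sm N[D])|+|N(D\sm N[C])|&\le|N(C)|+|N(D)|.\label{posimod}
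\end{align}

A set $S$ is \emph{well-linked} in a graph $H$ if $\min\{|A\cap S|,|B\cap S|\}\le|A\cap B|$ for every separation $(A,B)$ of~$H$. By Menger's theorem, any two $m$-subsets of $S$ are then joined by $m$ disjoint paths in~$H$.

\begin{lem}\label{lem_split}
Let $(C,D)$ be a separation of $G$ whose separator $S=C\cap D$ is not well-linked in~$G[C]$. Then $G[C]$ has a separation $(A,B)$ such that $(A,B\cup D)$ and $(B,A\cup D)$ are separations of $G$ of order less than~$|S|$.
\end{lem}

\begin{proof}
Let $(A,B)$ witness that $S$ is not well-linked. Then $(A,B\cup D)$ is a separation of order $|A\cap B|+|S\sm B|<|S\cap B|+|S\sm B|$. The other case is symmetrical.
\end{proof}

Let $k\in\N\cup\{\infty\}$. We call the side $C$ of a separation $(C,D)$ \emph{$k$-firm} if, for every separation $(A,B)$ of $G$ of order at most~$k$, one of $(A\cup C,B\cap D)$ and $(A\cap D,B\cup C)$ has order at most~$|A\cap B|$. With $S=C\cap D$, the first of these has order $|B\cap S|+|(A\cap B)\sm C|$. So the requirement is that
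\begin{equation}\label{firm}
\min\{|A\cap S|,|B\cap S|\}\le|A\cap B\cap C|.
\end{equation}
In particular, $C$ is $k$-firm for all $k$ if $S$ is well-linked in~$G[C]$.

Every edge at a node $t$ of a \td\ induces a separation. Its \emph{far side} is the union of the parts which that edge separates from~$t$. The next lemma says that a torso with firm far sides does not overstate the connectivity of~$G$. Well-linked separators are used for this purpose in~\cite{Korhonen}.

\begin{lem}\label{lem_lift}
Assume that all the far sides at $t$ are $k$-firm. Then for every separation $(A,B)$ of $G$ of order at most $k$ there is a separation $(A',B')$ of $H_t$ of order at most $|A\cap B|$ with $A\cap V_t\sub A'$ and $B\cap V_t\sub B'$.

In particular, sets that are $\ell$-cohesive in $H_t$, where $\ell\le k$, are $\ell$-cohesive in~$G$. If $k=\infty$, then sets that are well-linked in $H_t$ are well-linked in~$G$.
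\end{lem}

\begin{proof}
Let $(C_1,D_1),\dots,(C_m,D_m)$ be the separations at~$t$, with far sides~$C_i$. For $i=1,\dots,m$ in turn, replace $(A,B)$ with $(A\cup C_i,B\cap D_i)$ or $(A\cap D_i,B\cup C_i)$ without increasing its order. Since $D_i$ contains $V_t$ and all the other~$C_j$, this step removes no vertex of these sets from either side. So in the end every $C_i$ lies in one side, and we can restrict the separation to~$H_t$.
\end{proof}

An invariant \td\ is \emph{rooted} if it comes with a node, its \emph{root}, that is fixed by the group. Decompositions of torsos can be glued together invariantly, much as in~\cite{CG}.

\begin{lem}\label{lem_glue}
Let $(T,\cV)$ be an invariant \td\ of~$G$. For one node $t$ from every orbit let a rooted $\Gamma_t$-invariant \td\ $(T_t,\cV_t)$ of $H_t$ be given, and transfer it by $\Gamma$ to the other nodes in that orbit. Then the trees $T_t$, with their parts, can be joined up to form an invariant \td\ $(T',\cV')$ of $G$ with the following properties.
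\begin{enumerate}[\rm (i)]\itemsep0pt
\item It induces every separation that $(T,\cV)$ induces. Each of its adhesion sets is an adhesion set of $(T,\cV)$ or of some $(T_t,\cV_t)$.
\item Every node of $T_t$ has the same stabilizer in $\Gamma$ as in~$\Gamma_t$, and its torso in $(T',\cV')$ is a subgraph of its torso in $(T_t,\cV_t)$.
\item It is rooted if $(T,\cV)$ is.
\end{enumerate}
\end{lem}

\begin{proof}
For every edge $tt'$ of $T$, the set $V_t\cap V_{t'}$ is complete in~$H_t$. So the nodes of $T_t$ whose parts contain it form a non-empty subtree. Let $x(t,t')$ be the node of this subtree closest to the root, and join $x(t,t')$ to $x(t',t)$. This rule commutes with~$\Gamma$.

The nodes whose parts contain a given vertex $v$ form a subtree in each $T_t$ with $v\in V_t$, and the new edges connect these subtrees. So we have a \td. Its edge $x(t,t')x(t',t)$ induces the same separation as~$tt'$, whose separator is already complete in~$H_t$. An element of $\Gamma$ fixing a node of $T_t$ fixes~$t$. This gives (i) and~(ii). If $\Gamma$ fixes $t$, it fixes the root of~$T_t$.
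\end{proof}

\section{The core of an invariant tangle}\label{sec_core}

A \emph{tangle of order $\theta\ge 1$} is a set $\tau$ of separations of order less than $\theta$ that contains exactly one of $(A,B)$ and $(B,A)$ for each such separation, and has no elements $(A_i,B_i)$, not necessarily distinct, with $G[A_1]\cup G[A_2]\cup G[A_3]=G$. Thus $A\ne V$ for all $(A,B)\in\tau$, and we have the following.
\begin{txteq}\label{tangle}
A separation $(C,D)$ of order less than $\theta$ lies in $\tau$ if $C\sub A$ for some $(A,B)\in\tau$, or if it is the join of two elements of~$\tau$.
\end{txteq}
For this section we fix an invariant tangle $\tau$ of order~$\theta$. We wish to cut off enough of $G$, invariantly, that what remains is cohesive.

The \emph{boundary} $\partial A$ of a set $A\sub V$ consists of the vertices in $A$ with a neighbour outside~$A$. Put $A^\circ:=A\sm\partial A$, and call $A$ \emph{small} if $(A,V\sm A^\circ)\in\tau$. If $(A,B)\in\tau$, then $\partial A\sub A\cap B$ and $A$ is small. A small set $F$ is a \emph{flat} if $|\partial A|>|\partial F|$ for every small set $A\supsetneq F$.\footnote{The name comes from the matroid of a tangle~\cite{GMX}, for which Lemma~\ref{lem_flat} is standard.}

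\begin{lem}\label{lem_flat}
Let $A$ be small, and let $F$ and $F'$ be flats.
\begin{enumerate}[\rm (i)]\itemsep0pt
\item $A$ lies in a flat with at most $|\partial A|$ boundary vertices.
\item $A\cap F$ is small, and $|\partial(A\cap F)|<|\partial A|$ unless $A\sub F$.
\item $F\cap F'$ is a flat.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take a maximal small superset of $A$ with at most $|\partial A|$ boundary vertices.

(ii) Assume that $A\not\sub F$. The join of $(A,V\sm A^\circ)$ and $(F,V\sm F^\circ)$ has order greater than~$|\partial F|$: either its order is at least~$\theta$, or $A\cup F$ is small by~\eqref{tangle}. So their meet has order less than $|\partial A|$, by~\eqref{corner}, and lies in~$\tau$.

(iii) By (ii), $F\cap F'$ is small. If $A\supsetneq F\cap F'$, then (ii) gives $|\partial(F\cap F')|\le|\partial(A\cap F)|\le|\partial A|$, and one of these inequalities is strict.
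\end{proof}

A set $C\sub V$ is a \emph{pocket} if $(N[C],V\sm C)\in\tau$ and $|\partial A|\ge|N(C)|$ for every small set $A\supseteq N[C]$. These are the sets we allow ourselves to cut off.

\begin{lem}\label{lem_pocket}
Let $C$ be a pocket.
\begin{enumerate}[\rm (i)]\itemsep0pt
\item $N(C)$ is well-linked in $G-C$.
\item If $C'\sub C$ and $G$ has $|N(C')|$ disjoint $N(C')$--$N(C)$ paths, then $C'$ is a pocket. In particular, the components of $G[C]$ are pockets.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If not, Lemma~\ref{lem_split} gives a separation $(A,B)$ of $G-C$ such that $(A,B\cup N[C])$ and $(B,A\cup N[C])$ have order less than~$|N(C)|$. As $C$ is a pocket, their inverses are not in~$\tau$. So they lie in $\tau$ themselves, although $G[A]\cup G[B]\cup G[N[C]]=G$.

(ii) We have $(N[C'],V\sm C')\in\tau$ by~\eqref{tangle}. Let $A\supseteq N[C']$ be small. The join of $(A,V\sm A^\circ)$ and $(N[C],V\sm C)$ has order at least~$|N(C)|$, by~\eqref{tangle} and since $C$ is a pocket. So their meet has order at most~$|\partial A|$. It has $N(C')$ in its first side and $N(C)$ in its second, and hence $|\partial A|\ge|N(C')|$.
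\end{proof}

A \emph{core} of $\tau$ is an invariant set $L\sub V$ such that every component of $G-L$ is a pocket. For example, $V$ is a core. Our first lemma about cores is an invariant form of the exchange argument behind lean decompositions~\cite{BD,Thomas}; compare the pulling lemma of~\cite{KL}.

\begin{lem}\label{lem_pull}
For any two cores $L$ and $L'$ there is a core $X$ that is an $L$--$L'$ separator of minimum size. Every component of $G-X$ lies in a component of $G-L$ or of $G-L'$.
\end{lem}

\begin{proof}
Among the separations $(A,B)$ with $L\sub A$ and $L'\sub B$, those of minimum order are closed under meets, by~\eqref{corner}. The meet of all of them is invariant; let $X$ be its separator. By Menger's theorem there are $|X|$ disjoint $L$--$L'$ paths, one through each vertex of~$X$.

A component $C'$ of $G-X$ avoids $L$ or~$L'$, say~$L$. It thus lies in a component $C$ of~$G-L$. Every $x\in N(C')$ lies in $X\cap N[C]$, so its path meets $N(C)$ between $x$ and~$L$. By Lemma~\ref{lem_pocket}\,(ii), $C'$ is a pocket.
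\end{proof}

To find cores we use the uncrossing argument familiar from the atoms of transitive graphs~\cite{Watkins}.

\begin{lem}\label{lem_isolate}
Let $F$ be a flat and $\es\ne K\sub F^\circ$. Assume that every $g\in\Gamma$ either fixes both the sets $F$ and $K$ or satisfies $gF\cap K=\es$. Then there is a core $L$ disjoint from $K$ such that, for every component $C$ of $G-L$, the set $N[C]$ lies in an image of~$F$.
\end{lem}

\begin{proof}
Consider the sets $C$ with $K\sub C\sub F^\circ$ that minimize~$|N(C)|$. By~\eqref{submod} they are closed under intersection; let $C$ be the least of them. Since $|N(C)|\le|\partial F|$ and $N[C]\sub F$, we have $(N[C],V\sm C)\in\tau$. If $A\supseteq N[C]$ is small, then $K\sub(A\cap F)^\circ\sub F^\circ$. Hence $|N(C)|\le|\partial(A\cap F)|\le|\partial A|$ by Lemma~\ref{lem_flat}\,(ii). So $C$ is a pocket.

If $g$ fixes $F$ and $K$, it fixes~$C$. Otherwise our assumption for $g$ and $g^{-1}$ gives $K\sub C\sm N[gC]$ and $gK\sub gC\sm N[C]$. Both these differences thus have at least $|N(C)|$ neighbours, and by~\eqref{posimod} they have exactly that many. By the choice of $C$ we get $C\cap N[gC]=\es$. So distinct images of $C$ are disjoint and non-adjacent, and $L:=V\sm\bigcup_g gC$ is a core as required.
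\end{proof}

From now on, let $W$ be a core of minimum size. The point of the next lemma is that it bounds $W$ on many crossing flats at once, while counting their common boundary vertices only once.

\begin{lem}\label{lem_count}
Let $\Lambda\sub V$ be invariant, and let $Y$ be the union of all the flats whose boundary lies in~$\Lambda$. Then $|W\cap Y|\le|\Lambda|$.
\end{lem}

\begin{proof}
The set $\cF$ of these flats is invariant. It is closed under intersection, by Lemma~\ref{lem_flat}\,(iii) and since $\partial(F\cap F')\sub\partial F\cup\partial F'$. For $F\in\cF$ let $K_F$ be the set of those vertices outside $\Lambda$ for which $F$ is the least element of $\cF$ containing them. The sets $K_F\sub F^\circ$ are disjoint and have union $Y\sm\Lambda$. Moreover, $K_F$ meets $F'\in\cF$ only if $F\sub F'$.

Let $\cF_1,\dots,\cF_m$ be the orbits of~$\cF$, listed so that the size of their elements does not decrease. Put $K_i:=\bigcup_{F\in\cF_i}K_F$. Starting with $L_0:=V$ we construct cores $L_1,\dots,L_m$ such that
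\begin{enumerate}[(a)]\itemsep0pt
\item for every component $C$ of $G-L_i$, the set $N[C]$ lies in an element of $\cF_1\cup\dots\cup\cF_i$;
\item $|L_i|\le|L_{i-1}|-|K_i|$.
\end{enumerate}
If $K_i=\es$, put $L_i:=L_{i-1}$. Otherwise apply Lemma~\ref{lem_isolate} to some $F\in\cF_i$ and~$K_F$. The resulting core $L'$ is invariant, so it avoids all of~$K_i$. Let $L_i$ be the core that Lemma~\ref{lem_pull} provides for $L_{i-1}$ and~$L'$. It satisfies~(a). Since $K_i$ meets no element of an earlier orbit, (a) for $i-1$ gives $N[K_i]\sub L_{i-1}$. Every path from $K_i$ to $L'$ meets~$N(K_i)$. Therefore $L_{i-1}\sm K_i$ is an $L_{i-1}$--$L'$ separator, which proves~(b).

By~(a), $L_m$ contains $V\sm Y$. By~(b), $|L_m|\le|V|-|Y\sm\Lambda|$. Hence $|L_m\cap Y|\le|\Lambda|$. By Lemma~\ref{lem_pull} and the minimality of~$W$, there are $|W|$ disjoint $W$--$L_m$ paths. Each non-trivial one ends in a neighbour of a component of $G-L_m$, and hence in~$Y$. So all the paths that start in $W\cap Y$ end in $L_m\cap Y$.
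\end{proof}

We now count the images of a flat that contain a given vertex. Averaging over the group is a classical tool for isoperimetric inequalities, see e.g.~\cite{BS}. Here we combine it with the fact that chains of flats are short.

\begin{thm}\label{thm_core}
A core $W$ of minimum size satisfies $|A\cap W|\le|A\cap B|^2$ for all $(A,B)\in\tau$. In particular, $W$ is $(\theta-1)$-cohesive.
\end{thm}

\begin{proof}
By Lemma~\ref{lem_flat}\,(i) it suffices to show that $|F\cap W|\le r^2$ for every flat~$F$, where $r=|\partial F|$. For $r=0$ this is Lemma~\ref{lem_count} with $\Lambda=\es$, so let $r\ge1$. For $v\in V$ put
$$a(v):=|\{g\in\Gamma: v\in gF\}|\quad\text{and}\quad b(v):=|\{g\in\Gamma: v\in\partial(gF)\}|.$$
For every integer $j\ge0$, the set $\Lambda_j:=\{v: b(v)>j\}$ is invariant. We claim the following.
\begin{txteq}\label{chain}
If $a(v)>rj$, then $v$ lies in a flat whose boundary is contained in~$\Lambda_j$.
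\end{txteq}
Suppose not. We construct subsets $\Sigma_0\supseteq\dots\supseteq\Sigma_r$ of $\Gamma$ with $|\Sigma_i|\ge a(v)-ij>0$, beginning with $\Sigma_0:=\{g: v\in gF\}$. Given~$\Sigma_i$, the set $F_i:=\bigcap_{g\in\Sigma_i}gF$ is a flat containing~$v$. So it has a boundary vertex $u\notin\Lambda_j$. If $i<r$, we obtain $\Sigma_{i+1}$ from $\Sigma_i$ by deleting the at most $j$ elements $g$ with $u\in\partial(gF)$. Then $F_{i+1}$ contains all the neighbours of~$u$, so $F_{i+1}\supsetneq F_i$. As all these sets are flats, and $F_r$ lies in an image of~$F$, we obtain
$$1\le|\partial F_0|<|\partial F_1|<\dots<|\partial F_r|\le r.$$
This is impossible, which proves~\eqref{chain}.

By \eqref{chain} and Lemma~\ref{lem_count}, at most $|\Lambda_j|$ vertices $v\in W$ have $a(v)>rj$. Summing over $j$, and using that $W$ is invariant, we get
$$\frac{|\Gamma|\,|F\cap W|}{r}=\sum_{v\in W}\frac{a(v)}r\le\sum_{v\in W}\Big\lceil\frac{a(v)}r\Big\rceil\le\sum_{j\ge0}|\Lambda_j|=\sum_{v\in V}b(v)=|\Gamma|\,r.$$
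Thus $|F\cap W|\le r^2$.
\end{proof}

\section{From flowers to rings}\label{sec_ring}

We next study what happens when a large cohesive set ceases to be cohesive. For this section fix $\theta\ge1$, put $q:=\theta^2$, and assume the following.
\begin{txteq}\label{setting}
$W$ is an invariant $(\theta-1)$-cohesive set of $n>200q$ vertices, and some separation of order at most $\theta$ has at least $n/3$ vertices of $W$ in each side.
\end{txteq}

It will be convenient to describe separations by subsets of $\Omega:=V\cup E$. We regard a vertex as \emph{incident} with itself and with its edges. For $X\sub\Omega$ let $\ol X:=\Omega\sm X$, and let $V(X)$ be the set of vertices incident with an element of~$X$. Then $(V(X),V(\ol X))$ is a separation; let $S(X)$ be its separator. The \emph{order} of $X$ is $|S(X)|$, a submodular function by~\eqref{corner}. The \emph{weight} of $X$ is $\mu(X):=|X\cap W|$.

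If both $X$ and $\ol X$ have weight greater than~$q$, then $X$ has order at least~$\theta$. If its order is exactly~$\theta$, we call such a set a \emph{cut}. Submodularity gives:
\begin{txteq}\label{uncross}
If $X$ and $Y$ are cuts and $\mu(X\cap Y),\,\mu(\ol X\cap\ol Y)>q$, then $X\cap Y$ and $X\cup Y$ are cuts.
\end{txteq}
We also have:
\begin{txteq}\label{linked}
If $X$ is a cut and $\mu(X)>2q$, then $S(X)$ is well-linked in $G[V(X)]$.
\end{txteq}
Indeed, otherwise Lemma~\ref{lem_split} writes $V(X)$ as $A\cup B$, where $(A,B\cup V(\ol X))$ and $(B,A\cup V(\ol X))$ have order less than~$\theta$. Then $A$ and $B$ each contain at most $q$ vertices of~$W$, a contradiction.

Call a cut $Y$ \emph{stable} if $\mu(Y),\mu(\ol Y)>2q$ and every image of $Y$ equals $Y$ or is disjoint from it. We shall be able to decompose $G$ along the images of any stable cut. Our aim is to find the structure that is forced when there is none.

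Two cuts $U$ and $U'$ form a \emph{flower} if its four \emph{petals}
$$P_1:=U\sm U',\quad P_2:=U\cap U',\quad P_3:=U'\sm U,\quad P_4:=\ol{U\cup U'}$$
all have weight greater than~$2q$. The petals are then cuts, by~\eqref{uncross}. We read their indices modulo~4. The \emph{centre} $Z$ of the flower is the set of vertices incident with all four petals. The \emph{link} $M_i$ is the set of vertices incident with $P_i$ and $P_{i+1}$ but with no other petal. Flowers come from matroid theory~\cite{AO,OSW}, and they are central in~\cite{BCKP}; the basic properties in the next lemma are of the kind found there.

\begin{lem}\label{lem_flower}
Every flower has the following properties.
\begin{enumerate}[\rm (i)]\itemsep0pt
\item Every vertex incident with more than one petal lies in $Z$ or in a link. The links all have the same size~$w$, and $|Z|+2w=\theta$.
\item For every $i$ there are $w$ disjoint $M_{i-1}$--$M_i$ paths in $G[V(P_i)]-Z$.
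\item If $w\ge1$, then one component $D$ of $G-Z$ contains all the links and all but at most $q$ vertices of~$W$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\sum_i|S(P_i)|=4\theta=2|S(U)|+2|S(U')|$. A vertex that is incident with just one petal, or lies in a link, contributes equally to both sides. Any other vertex contributes 4 on the right, and on the left the number of its petals. So it lies in~$Z$. The cuts $P_i$ and $P_i\cup P_{i+1}$ now give $\theta=|Z|+|M_{i-1}|+|M_i|=|Z|+|M_{i-1}|+|M_{i+1}|$.

(ii) Link $Z\cup M_{i-1}$ to $Z\cup M_i$ by~\eqref{linked}.

(iii) Let $D$ be a component of $G-Z$ meeting~$S(P_i)$. Split $P_i$ into the set $P'$ of its elements incident with $D$ and the rest,~$P''$. Then $S(P')\sub Z\cup(S(P_i)\cap D)$ and $S(P'')\sub S(P_i)\sm D$. So $P''$ has order less than~$\theta$, and hence weight at most~$q$. Then $\mu(P')>q$, so $P'$ has order~$\theta$ and $M_{i-1}\cup M_i\sub D$. Repeating this for the other petals shows that $D$ contains all the links. Finally, $(V\sm D,D\cup Z)$ has order less than~$\theta$ and $|D\cap W|\ge\mu(P')>q$, so $|W\sm D|\le q$.
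\end{proof}

Let us wind $G-Z$ around the circle~$\RZ$. Place the vertices incident only with $P_i$ at~$\frac i4$, and those of $M_i$ at $\frac i4+\frac18$. For every edge $uv$ of $G-Z$ let $\lambda(u,v)\in[-\frac14,\frac14]$ represent the position of $v$ minus that of~$u$. Put $\ell(v):=\frac14$ if $v$ lies in a link, and $\ell(v):=0$ otherwise. Then
\begin{equation}\label{lengths}
|\lambda(u,v)|\le\tfrac12\big(\ell(u)+\ell(v)\big)\quad\text{and}\quad\sum_v\ell(v)=w.
\end{equation}
The sum of $\lambda$ along a closed walk is an integer, its \emph{winding number}. Renumbering the petals by a rotation or reflection changes this function at most by its sign. The paths from Lemma~\ref{lem_flower}\,(ii) combine to disjoint directed cycles, the \emph{strands}. Each of these $4w$ paths contributes~$\frac14$, so the winding numbers of the strands sum to~$w$.

Call two flowers \emph{equivalent} if they have the same centre and, up to one global sign, the same winding numbers.

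\begin{lem}\label{lem_equiv}
Any two flowers formed with the same cut $U$ are equivalent.
\end{lem}

\begin{proof}
Let the flowers split $U$ into the petals $P_1,P_2$ and $P'_1,P'_2$, respectively. Each of these four sets meets a petal from the other pair in weight greater than~$q$. So we may number them so that $\mu(P_1\cap P'_1)>q$ and $\mu(P_2\cap P'_2)>q$. By~\eqref{uncross}, the sets $Q_1:=P_1\cap P'_1$ and $Q_2:=P_2\cup P'_2$ form a third partition of $U$ into two cuts.

For $Q\sub U$ put $\sigma(Q):=V(Q)\cap V(\ol U)$. Then $S(Q_j)$ is the disjoint union of $\sigma(Q_j)$ and $(V(Q_1)\cap V(Q_2))\sm V(\ol U)$. Hence $|\sigma(Q_1)|=|\sigma(Q_2)|$, and likewise $|\sigma(P_1)|=|\sigma(P_2)|$. As $\sigma(Q_1)\sub\sigma(P_1)$ and $\sigma(Q_2)\supseteq\sigma(P_2)$, both inclusions are equalities. The same holds for the~$P'_j$. So the flowers agree on $\sigma(P_1)=Z\cup M_4$ and $\sigma(P_2)=Z\cup M_2$, and therefore on $Z$ and~$M_4$.

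The winding number of a closed walk is the net number of times it passes at a vertex of $M_4$ from an edge in $\ol U$ to an edge in~$U$. So the flowers agree on this too.
\end{proof}

\begin{lem}\label{lem_dich}
There is a stable cut, or a flower that is equivalent to all its images.
\end{lem}

\begin{proof}
Choose a cut $U$ of maximum weight subject to $\mu(U)\le n/2$. If $(A,B)$ is the separation in~\eqref{setting}, then $A\cup E(G[A])$ or its complement is a candidate. Hence
$$\mu(U)\ge n/3-\theta>65q.$$

\emph{Case 1: for some $g\in\Gamma$, the cuts $U$ and $gU$ form a flower $\Phi$ whose petals all have weight greater than~$8q$.}

Then every petal has weight less than $n/2-4q$. This is clear for those inside $U$ or~$gU$. The fourth petal $P$ is the complement of a cut heavier than~$U$, so $\mu(P)\le\mu(U)$ by the choice of~$U$. Since also $\mu(P)<n-\mu(U)-8q$, the bound follows.

Let $\Phi'$ be an image of~$\Phi$. Write $U_1,U_2$ and $U'_1,U'_2$ for the cuts forming $\Phi$ and~$\Phi'$. If some $U_i$ forms a flower with some~$U'_j$, then $\Phi$ and $\Phi'$ are equivalent by two applications of Lemma~\ref{lem_equiv}. Suppose not. Then for all $i,j$ there are $A_{ij}\in\{U_i,\ol{U_i}\}$ and $B_{ij}\in\{U'_j,\ol{U'_j}\}$ with $\mu(A_{ij}\cap B_{ij})\le2q$. If $A_{i1}\ne A_{i2}$, then the petal $B_{i1}\cap B_{i2}$ of $\Phi'$ has weight at most~$4q$, which is not the case. So $A_{ij}=:A_i$ does not depend on~$j$, and likewise $B_{ij}=:B_j$ does not depend on~$i$. Now $(A_1\cup A_2)\cap(B_1\cup B_2)$ has weight at most~$8q$. Its complement is the union of a petal of $\Phi$ and a petal of~$\Phi'$, so it has weight less than $n-8q$. This is a contradiction.

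\emph{Case 2: there is no such~$g$.}

Note that $\mu(U\sm gU)=\mu(gU\sm U)$ and $\mu(\ol{U\cup gU})\ge\mu(U\cap gU)$. So every $g\in\Gamma$ satisfies $\mu(U\sm gU)\le8q$ or $\mu(U\cap gU)\le8q$. The elements of the first kind form a subgroup~$\Delta$, since a product $g$ of two of them has $\mu(U\cap gU)\ge\mu(U)-16q>8q$. Its index is at most~3, because the images of $U$ under elements of four different cosets would have a union of weight at least $4\mu(U)-48q\ge 4n/3-52q>n$.

We first replace $U$ with a $\Delta$-invariant cut. For $X\sub\Omega$ let $d(X)$ be the mean of $\mu(X\sd gU)$ over all $g\in\Delta$. Consider the sets that minimize $d$ among all sets of order at most~$\theta$. If $X$ and $X'$ are two of them, then $d(X)=d(X')\le d(U)\le16q$. So some $g\in\Delta$ has $\mu(X\sd gU)+\mu(X'\sd gU)\le32q$. Then $X\cap X'$ and $\ol{X\cup X'}$ have weight greater than~$q$, and \eqref{uncross} shows that $X\cap X'$ and $X\cup X'$ are cuts. As $d$ is modular, they are minimizers too. Let $X$ be the least minimizer. It is $\Delta$-invariant, so $\mu(X\sd U)=d(X)\le16q$.

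There are at most two sets $hX$ with $h\notin\Delta$, and each has $\mu(U\cap hX)\le8q+\mu(X\sm U)$. Deleting them from $X$ leaves a $\Delta$-invariant set $K$ with
$$\mu(K)\ge\mu(U)-\mu(U\sm X)-2\big(8q+\mu(X\sm U)\big)\ge\mu(U)-48q>2q.$$
Also $\mu(\ol X)\ge n/2-16q>2q$. By~\eqref{uncross} there is a least cut $Y$ with $K\sub Y\sub X$, and this is $\Delta$-invariant. For $h\notin\Delta$ we have $K\sub Y\sm hY$ and $hK\sub hY\sm Y$. So $Y\sm hY$ is a cut, again by~\eqref{uncross}, and hence equals~$Y$. Thus $Y$ is stable.
\end{proof}

For the rest of this section assume that there is no stable cut. Fix a flower that is equivalent to all its images, with the notation introduced above. Its centre $Z$ is invariant. Let
$$R:=Z\cup\bigcup_{g\in\Gamma}g(M_1\cup\dots\cup M_4).$$
If $w\ge1$, then $D$ is invariant too, being the only component of $G-Z$ with a closed walk of non-zero winding number. Cyclic structure has been obtained from covering spaces in~\cite{DM} and~\cite{BCKP}. Our winding numbers encode such a covering, and we obtain a ring from them by averaging.

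\begin{lem}\label{lem_arcs}
Let $w\ge1$. Then $\Gamma$ acts by isometries on~$\RZ$, and there are closed arcs $\alpha(v)$ for $v\in D$, possibly single points, such that
\begin{enumerate}[\rm (i)]\itemsep0pt
\item $\alpha(gv)=g\alpha(v)$ for all $g$ and $v$, and the arcs of adjacent vertices meet;
\item the length of $\alpha(v)$ is at most~$\frac14$, and it is positive exactly when $v\in R$;
\item all but finitely many points lie in exactly $w$ of the arcs.
\end{enumerate}
\end{lem}

\begin{proof}
Every $g\in\Gamma$ multiplies all winding numbers by a sign~$\varepsilon_g$. As they are not all zero, $g\mapsto\varepsilon_g$ is a homomorphism. Put
$$\lambda^*(u,v):=\frac1{|\Gamma|}\sum_{g\in\Gamma}\varepsilon_g\,\lambda(gu,gv)\quad\text{and}\quad\ell^*(v):=\frac1{|\Gamma|}\sum_{g\in\Gamma}\ell(gv).$$
These functions satisfy~\eqref{lengths}, and $\lambda^*(gu,gv)=\varepsilon_g\lambda^*(u,v)$. The sum of $\lambda^*$ along a closed walk is still its winding number, an integer. So there is a map $\pi\colon D\to\RZ$ with $\pi(v)-\pi(u)\equiv\lambda^*(u,v)$ for all edges $uv$ in~$D$. As $D$ is connected, $c_g:=\pi(gv)-\varepsilon_g\pi(v)$ does not depend on~$v$. The maps $x\mapsto\varepsilon_gx+c_g$ define an action of~$\Gamma$. Let $\alpha(v)$ be the arc with midpoint $\pi(v)$ and length~$\ell^*(v)$. Then (i) and (ii) hold.

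Summing over the directed edges $uv$ of the strands, we have
$$w=\sum_{uv}\lambda^*(u,v)\le\sum_{uv}\tfrac12\big(\ell^*(u)+\ell^*(v)\big)\le\sum_{v\in D}\ell^*(v)=w.$$
So equality holds throughout:
\begin{txteq}\label{endtoend}
Every vertex of $R\sm Z$ lies on a strand, and every directed edge $uv$ of a strand has $\lambda^*(u,v)=\frac12(\ell^*(u)+\ell^*(v))$.
\end{txteq}
The arcs along a strand are therefore laid end to end, and they go round the circle as often as its winding number says. This proves~(iii).
\end{proof}

In order to use $R$ as a part, we have to check that it is well attached to the rest of the graph. Here we allow $w=0$, in which case $R=Z$.

\begin{lem}\label{lem_attach}
For every component $C$ of $G-R$ we have $N[C]\ne V$ and $|N(C)|\le\theta$, and $N(C)$ is well-linked in $G-C$.
\end{lem}

\begin{proof}
As $C$ is connected and avoids $Z$ and the links, it is incident with only one petal~$P$. So $N[C]\sub V(P)$, and $V(P)\ne V$ since $\mu(\ol P)>\theta$. Let us show the following.
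\begin{txteq}\label{outward}
There are $|N(C)|$ disjoint $N(C)$--$S(P)$ paths in $G[V(P)]-C$.
\end{txteq}
For the vertices in $Z$ we take trivial paths. If $N(C)\not\sub Z$, then $w\ge1$ and $C\sub D$. All closed walks in $G[V(P)\cap D]$ have winding number zero. So we can give the vertices $v$ of this graph real intervals $\beta(v)$ of length~$\ell^*(v)$ whose midpoints differ by $\lambda^*$ along every edge. Intervals of adjacent vertices meet. Hence all the vertices of $C$ receive the same interval~$\{p\}$, and $p\in\beta(v)$ for all $v\in N(C)\sm Z$.

By~\eqref{endtoend}, every vertex of $N(C)\sm Z$ lies on one of the $w$ paths $Q$ through $P$ from Lemma~\ref{lem_flower}\,(ii), and the intervals along $Q$ are laid end to end. The vertices $v$ of $Q$ with $p\in\beta(v)$ thus form a subpath~$Q'$. Its inner vertices have length zero, so they are not in~$R$. Therefore $Q$ meets $C$ only in~$Q'$, and it meets $N(C)$ only in ends of~$Q'$. From each such end follow $Q$, away from~$Q'$, to~$S(P)$. This proves~\eqref{outward}, and hence that $|N(C)|\le\theta$.

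Consider the \td\ of $G-C$ with the two parts $V(P)\sm C$ and~$V(\ol P)$. In the torso of the first part, $S(P)$ is complete, so it lies in one side of every separation. By~\eqref{outward}, $N(C)$ is well-linked in this torso. By \eqref{linked} for $\ol P$ and Lemma~\ref{lem_lift}, it is well-linked in $G-C$.
\end{proof}

For an invariant set $L\sub V$, the \emph{star} of $L$ is the invariant \td\ with root part $L$ and one leaf part $N[C]$ for every component $C$ of~$G-L$. We can now read off the two kinds of cyclic parts that occur in our theorems.

\begin{thm}\label{thm_ring}
Let $w\ge1$.
\begin{enumerate}[\rm (i)]\itemsep0pt
\item In the star of~$R$, the part $R$ is a ring of order~$\theta$.
\item If every component of $G-W$ has fewer than $\theta$ neighbours, then in the star of $W$ the part $W$ has a circular decomposition of width at most~$4\theta^2$.
\end{enumerate}
\end{thm}

\begin{proof}
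Extend $\alpha$ to $V$ by giving the vertices outside $D$ the whole circle. The sets of adjacent vertices still meet.

(i) If a component $C$ of $G-R$ has a neighbour outside~$Z$, then all its vertices have the same one-point arc. This point lies in $\alpha(v)$ for all $v\in N(C)$. So the assertion follows from Lemma~\ref{lem_arcs}.

(ii) For $v\in W$ let $\alpha'(v)$ be the union of $\alpha(v)$ and all the sets $\alpha(u)$ with $u$ in a component of $G-W$ adjacent to~$v$. This defines a circular decomposition of~$W$. To bound its width, consider a point $p$ and put
$$B_p:=\{v\in R: p\in\alpha(v)\}\quad\text{and}\quad C_p:=\{v\in D\sm R:\pi(v)=p\}.$$
By Lemma~\ref{lem_arcs}\,(iii) we have $|B_p|\le|Z|+2w=\theta$. Moreover, $N(C_p)\sub B_p$.

We claim that $|C_p\cap W|\le2q$. Let $Y\sub\Omega$ consist of the elements incident with~$C_p$, so that $\mu(Y)=|C_p\cap W|$. Every image of $Y$ equals $Y$ or is disjoint from it. The separators of $Y$ and of the sets $Y\cap P_i$ all lie in~$B_p$. If $\mu(Y\cap P_i)>q$, then $Y\cap P_i$ has order~$\theta$, so $B_p\sm Z$ is non-empty and all its vertices are incident with~$P_i$. This can happen for at most two values of~$i$. The other two petals show that $\mu(\ol Y)>2q$. Since $Y$ is not a stable cut, the claim follows.

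Now let $v\in W$ with $p\in\alpha'(v)\sm\alpha(v)$. Follow a path from $v$ through a component of $G-W$ to its first vertex $u$ with $p\in\alpha(u)$. The set of the preceding vertex misses~$p$, so that vertex lies in $D$ and has no neighbour in~$C_p$. Hence $u\in B_p$. Thus $v$ is a neighbour of one of the at most $\theta$ components of $G-W$ that meet~$B_p$, and there are at most $\theta(\theta-1)$ such~$v$. The vertices $v$ with $p\in\alpha(v)$ lie in $V\sm D$, in $B_p$ or in~$C_p$. So the width is at most $\theta(\theta-1)+q+\theta+2q=4\theta^2$.
\end{proof}

\section{Decomposing the graph}\label{sec_dec}

For $k\in\N$, call a part of an invariant \td\ \emph{$k$-good} if it satisfies one of (i)--(iii) in Theorem~1. Call it \emph{$\infty$-good} if, for every $k\in\N$, it satisfies one of (i)--(iii) in Theorem~2. By Lemmas \ref{lem_lift} and~\ref{lem_glue}\,(ii), goodness survives gluing:
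\begin{txteq}\label{inherit}
If all the far sides at $t$ are $k$-firm, then the $k$-good parts of $(T_t,\cV_t)$ in Lemma~\ref{lem_glue} are $k$-good parts of $(T',\cV')$.
\end{txteq}
We first ignore the blocks and tangles that are to be distinguished.

\begin{thm}\label{thm_main}
For every $k\in\N\cup\{\infty\}$, every finite graph $G$ and every finite group $\Gamma$ acting on it, there is a rooted invariant \td\ of $G$ of adhesion at most~$k$ whose parts are all $k$-good.
\end{thm}

\begin{proof}
We apply induction on~$|G|$, the empty graph being trivial. It suffices to find a rooted invariant \td\ of adhesion at most $k$ in which every node $t$ either has a $k$-good part or is \emph{reducible}: $V_t\ne V$, and all the far sides at $t$ are $k$-firm. Indeed, we can then leave the good parts whole and decompose the other torsos $H_t$ by the induction hypothesis for~$\Gamma_t$. Lemma~\ref{lem_glue} and~\eqref{inherit} finish the proof.

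If $G$ is disconnected, we take the star of~$\es$. Otherwise $\{(\es,V)\}$ is an invariant tangle of order~1. Let $\tau$ be an invariant tangle whose order $\theta$ is maximum subject to $\theta\le k+1$; this exists also for $k=\infty$, since no tangle has order greater than~$|G|$. Let $W$ be a core of $\tau$ of minimum size. By Theorem~\ref{thm_core}, $W$ is $(\theta-1)$-cohesive. The star of $W$ has adhesion less than~$\theta$, and its leaves are reducible by Lemma~\ref{lem_pocket}\,(i). If $\theta=k+1$ or $|W|\le200\theta^2$, then $W$ is $k$-good and we take this star.

So assume that $\theta\le k$ and $|W|>200\theta^2$. Then \eqref{setting} holds: otherwise the separations $(A,B)$ of order at most $\theta$ with $|A\cap W|<|W|/3$ would form an invariant tangle of order $\theta+1$.

Suppose first that there is a stable cut~$Y$. Take the star-shaped \td\ with a leaf part $V(Y')$ for every image $Y'$ of~$Y$, and with the root part obtained from $V$ by deleting all the sets $V(Y')\sm S(Y')$. Since these images are disjoint, it is a \td, and it induces the separations $(V(Y'),V(\ol{Y'}))$ of order~$\theta$. Both their sides are $k$-firm by~\eqref{linked}. As $\mu(Y),\mu(\ol Y)>\theta$, no part equals~$V$. So all the nodes are reducible.

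Suppose now that there is no stable cut, and let $R$ and $w$ be as in Section~\ref{sec_ring}. By Lemma~\ref{lem_attach}, the star of $R$ has adhesion at most $\theta$ and reducible leaves. If $w=0$, then $R$ is the separator of a petal. It is well-linked in $G$ by~\eqref{linked}, and hence $k$-good. If $w\ge1$ and $k$ is finite, then $R$ is $k$-good by Theorem~\ref{thm_ring}\,(i). In both these cases we take the star of~$R$.

If $w\ge1$ and $k=\infty$, we take the star of~$W$. Its root part is $\ell$-cohesive for $\ell<\theta$. For $\ell\ge\theta$ it has a circular decomposition of width at most~$4\ell^2$, by Theorem~\ref{thm_ring}\,(ii). So it is $\infty$-good.
\end{proof}

It remains to combine Theorem~\ref{thm_main} with the known canonical decompositions. A $k$-block $b$ is \emph{robust} if it has the following property: whenever $(C,D)$ is a separation of order $s\le k$ with $b\sub C$, and $(A,B)$ is a separation such that
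\begin{equation}\label{twocorners}
(A\cap C,B\cup D)\ \text{ and }\ (B\cap C,A\cup D)\ \text{ both have order less than }s,
\end{equation}
we have $b\sub A$ or $b\sub B$.\footnote{In \cite{CDHS} this is required for $s=k$ only. It follows for smaller $s$ by \cite[Lemma~6.2]{CDHS}.} We use the following extensions of the two theorems of~\cite{CDHS}.

\begin{thm}\label{thm_known}
Let $G$ be a finite graph.
\begin{enumerate}[\rm (i)]\itemsep0pt
\item {\rm\cite[Theorem 1]{CG}} For every $k\ge0$, $G$ has an $\Aut(G)$-invariant \td\ of adhesion at most $k$ that efficiently distinguishes all its $k$-blocks and tangles of order $k+1$ and has every separable $k$-block as a part.
\item {\rm\cite[Theorem 3]{DHL}} $G$ has an $\Aut(G)$-invariant \td\ that efficiently distinguishes all its distinguishable tangles and robust blocks.
\end{enumerate}
\end{thm}

Here, as in Theorem~1, a block and a tangle that orient all separations alike count as the same.

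\begin{lem}\label{lem_efficient}
Let $(C,D)$ efficiently distinguish two blocks or tangles. If each of them is a tangle or a $k$-block, then $C$ and $D$ are $k$-firm. If each is a tangle or a robust block, then $C$ and $D$ are $\infty$-firm.
\end{lem}

\begin{proof}
Suppose that $(A,B)$ witnesses that $C$ is not firm as claimed. By~\eqref{corner}, we have \eqref{twocorners} with $s=|C\cap D|$. The block or tangle that points to $D$ orients the two separations in \eqref{twocorners} towards their second sides. By efficiency, so does the one that points to~$C$. It cannot be a tangle, since $G[A\cap C]\cup G[B\cap C]\cup G[D]=G$. So it is a block $b\sub C$, and $|b|>s$. Now $b$ lies in $A$ or in~$B$, because it is a $k$-block and $|A\cap B|\le k$, or because it is robust. But then $b$ lies in the separator of one of the separations in~\eqref{twocorners}, which is too small.
\end{proof}

\begin{proof}[Proof of Theorem 1]
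Let $\Gamma:=\Aut(G)$, and start from the decomposition in Theorem~\ref{thm_known}\,(i). Call a node a \emph{block node} if its part is a $k$-block. Keep those edges of the tree that efficiently distinguish two of the $k$-blocks and tangles of order $k+1$. Keep also every edge at a block node whose far side is not contained in that block. Contract all the other edges, merging their parts. The result is still invariant\footnote{Every leaf now has a vertex that lies in no other part. So an automorphism of $G$ induces a unique automorphism of the tree, and these form an action.} and has all the properties in Theorem~\ref{thm_known}\,(i).

Every $k$-block is $k$-cohesive, so the block nodes have $k$-good parts. Let $t$ be any other node. We show that each far side $C$ at~$t$, with adhesion set $S$ say, is $k$-firm. This follows from Lemma~\ref{lem_efficient} unless the edge leads to a block node. In that case its block $b$ satisfies $S\sub b\sub C$. Any separation $(A,B)$ of order at most $k$ has $b$ in one side, say in~$A$. Then $B\cap S\sub A\cap B\cap C$, which gives~\eqref{firm}.

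Apply Theorem~\ref{thm_main} to $H_t$ and $\Gamma_t$ for these nodes~$t$, leave the block nodes whole, and glue by Lemma~\ref{lem_glue}. The new decomposition has adhesion at most~$k$ and retains the induced separations and the block parts. All its parts are $k$-good by~\eqref{inherit}.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Start from the decomposition in Theorem~\ref{thm_known}\,(ii), and contract every edge that does not efficiently distinguish two tangles or robust blocks. By Lemma~\ref{lem_efficient}, all far sides are now $\infty$-firm. Apply Theorem~\ref{thm_main} with $k=\infty$ to the torsos, and use Lemma~\ref{lem_glue} and~\eqref{inherit}.
\end{proof}

The sequence of decompositions in \cite[Theorem~2]{CDHS} can be recovered from Theorem~2 by contracting, for each~$k$, the edges whose adhesion sets have more than $k$ vertices.

\section{Examples and consequences}\label{sec_ex}

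Our examples are vertex-transitive graphs, on which an invariant decomposition can do very little.

\begin{lem}\label{lem_trans}
If $G$ is connected and vertex-transitive, then every $\Aut(G)$-invariant \td\ of $G$ has $V$ as a part. If its adhesion is less than~$|G|$, then the node of this part is fixed by $\Aut(G)$.
\end{lem}

\begin{proof}
As $G$ is connected, the nodes with non-empty parts form a subtree whose adhesion sets are all non-empty. The group fixes a node or an edge of this subtree. The corresponding part or adhesion set is invariant and non-empty, so it equals~$V$.
\end{proof}

\begin{ex}
Let $k=2w\ge2$, and let $G$ be the $w$th power of a long cycle. Some separation of order $k$ splits $V$ evenly. So by Lemma~\ref{lem_trans}, outcome (iii) cannot be omitted from either theorem.
\end{ex}

\begin{ex}
Let $k=4j\ge4$, and let $G$ be the $m\times m$ toroidal grid, with $m$ large in terms of~$k$. A graph with a circular decomposition of width $d$ has tree-width less than~$2d$, while $G$ has tree-width at least~$m$. So the part $V$ satisfies neither (i) nor~(iii), even if their bounds are replaced with other functions of~$k$. A ball of radius $j$ is the smaller side of a separation of order~$k$, and it has $2j^2+2j+1>k^2/8$ vertices. Thus the bound in~(ii) is best possible up to a factor of~8.
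\end{ex}

For graphs of small tree-width, outcome (ii) disappears.

\begin{cor}\label{cor_tw}
Every finite graph $G$ of tree-width less than $k$ has an $\Aut(G)$-invariant \td\ of adhesion at most~$k$ in which every part has at most $200k^2$ vertices or is a ring of order at most~$k$.
\end{cor}

\begin{proof}
For every $X\sub V$, such a graph has a separation of order at most $k$ with at least $|X|/3$ vertices of $X$ in each side~\cite{GMII}. So $k$-cohesive sets have at most $3k^2$ vertices.
\end{proof}

\begin{ex}
The bound in Corollary~\ref{cor_tw} has to be quadratic too. For odd $m\ge 3$, the $m\times m$ toroidal grid has tree-width less than $k:=2m+1$. Its part $V$ has $m^2$ vertices, and we claim that it is not a ring. The two unit translations have odd order, so they would act on the circle by rotations, through $a$ and $b$ say. Conjugating them by the reflection of one coordinate gives $(-a,b)=\pm(a,b)$, so $a=0$ or $b=0$. Swapping the coordinates gives $a=\pm b$. Hence all the vertices would be assigned the same set, which is impossible in a ring.
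\end{ex}

Following DeVos and Mohar~\cite{DM}, call a vertex-transitive graph \emph{$(s,t)$-ring-like} if its vertices can be partitioned into cyclically arranged classes of size~$s$ so that the automorphisms preserve this arrangement and adjacent vertices lie in classes at most $t$ apart. Let $A$ be a set of at most half the vertices, with $|N(A)|=k$ and $G[N[A]]$ connected. They proved that if $G$ has diameter at least $31(k+1)^2$, then $|A|\le2k^3+k^2$ or $G$ is $(s,t)$-ring-like with $2st\le k$. They suggested that a quadratic bound should hold, and that the assumption on the diameter might be unnecessary. For finite graphs, Theorem~1 gives this dichotomy with both improvements.\footnote{The theorem in~\cite{DM} also covers infinite graphs and describes $A$ in the ring-like case, which we do not. See~\cite{TT} for isoperimetric inequalities obtained from the structure theory of transitive graphs of polynomial growth.}

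\begin{cor}
Let $G$ be a finite connected vertex-transitive graph, and let $A$ be a non-empty set of at most $|G|/2$ vertices with $|N(A)|=k$. Then $|A|\le k^2$, or $|G|\le200k^2$, or $G$ is $(s,t)$-ring-like with $2st\le k$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem_trans}, the decomposition in Theorem~1 has a fixed node with part~$V$. If $V$ is $k$-cohesive, then the separation $(N[A],V\sm A)$ shows that $|A|\le k^2$. So assume that $V$ is a ring of order $z+2w\le k$. By transitivity $z=0$, all the arcs have the same length, and each arc that occurs belongs to the same number $s$ of vertices. Take these sets of $s$ vertices as classes, arranged by the initial points of their arcs.

Let $[x,y]$ be one of the arcs. The arcs that start in $(x,y]$ are precisely those that contain the points just beyond~$y$. So they belong to $t:=w/s$ classes. If two distinct arcs meet, then one of them starts in the other. Hence adjacent vertices lie in classes at most $t$ apart, and $2st=2w\le k$.
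\end{proof}

\section{Outlook}

Our results leave three questions open.

The first is whether the circular decompositions in Theorem~2 can be replaced with rings of order at most~$k$. In our proof the core $W$ is cohesive and the set $R$ is a ring, but we have not shown that one set can be both.

The second concerns the constants. The optimal coefficient of the square in the definition of `cohesive' lies between $\frac18$ and~$1$. The constant 200 comes from the rough estimates in Lemma~\ref{lem_dich}, which we have not tried to optimize.

The third is algorithmic. We used the automorphism group itself, both to define cores and to average over flowers. It would be interesting to have a construction that makes no choices and needs no knowledge of the group, and to know whether the decomposition in Theorem~1 can be found in polynomial time for fixed~$k$.

\small
\begin{thebibliography}{99}\itemsep0pt

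\bibitem{AO} J.~Aikin and J.~Oxley. The structure of crossing separations in matroids. \emph{Adv. in Appl. Math.} 41, 2008.

\bibitem{Albrechtsen} S.~Albrechtsen. Optimal trees of tangles: refining the essential parts. arXiv:2304.12078.

\bibitem{BS} L.~Babai and M.~Szegedy. Local expansion of symmetrical graphs. \emph{Combin. Probab. Comput.} 1, 1992.

\bibitem{BD} P.~Bellenbaum and R.~Diestel. Two short proofs concerning tree-decompositions. \emph{Combin. Probab. Comput.} 11, 2002.

\bibitem{BCKP} R.~Bourneuf, J.~Carmesin, J.~Kurkofka and T.~Planken. An approximate cactus-decomposition for vertex-connectivity. arXiv:2611.01772.

\bibitem{CDHH14} J.~Carmesin, R.~Diestel, M.~Hamann and F.~Hundertmark. $k$-Blocks: a connectivity invariant for graphs. \emph{SIAM J. Discrete Math.} 28, 2014.

\bibitem{CDHH16} J.~Carmesin, R.~Diestel, M.~Hamann and F.~Hundertmark. Canonical tree-decompositions of finite graphs I. Existence and algorithms. \emph{J. Combin. Theory Ser.~B} 116, 2016.

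\bibitem{CDHS} J.~Carmesin, R.~Diestel, F.~Hundertmark and M.~Stein. Connectivity and tree structure in finite graphs. \emph{Combinatorica} 34, 2014. arXiv:1105.1611.

\bibitem{CG} J.~Carmesin and J.\,P.~Gollin. Canonical tree-decompositions of a graph that display its $k$-blocks. \emph{J. Combin. Theory Ser.~B} 122, 2017. arXiv:1506.02904.

\bibitem{CK} J.~Carmesin and J.~Kurkofka. Canonical decompositions of 3-connected graphs. arXiv:2304.00945.

\bibitem{CLPPS} M.~Cygan, D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk and S.~Saurabh. Minimum bisection is fixed-parameter tractable. \emph{SIAM J. Comput.} 48, 2019.

\bibitem{DM} M.~DeVos and B.~Mohar. Small separations in vertex transitive graphs. arXiv:1110.4885.

\bibitem{Diestel} R.~Diestel. \emph{Graph Theory}. Springer, 5th edition, 2017.

\bibitem{DHL} R.~Diestel, F.~Hundertmark and S.~Lemanczyk. Profiles of separations: in graphs, matroids, and beyond. \emph{Combinatorica} 39, 2019. arXiv:1110.6207.

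\bibitem{Erde} J.~Erde. Refining a tree-decomposition which distinguishes tangles. \emph{SIAM J. Discrete Math.} 31, 2017.

\bibitem{Korhonen} T.~Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. \emph{Proc. STOC}, 2025.

\bibitem{KL} T.~Korhonen and D.~Lokshtanov. An improved parameterized algorithm for treewidth. \emph{Proc. STOC}, 2023.

\bibitem{KP} J.~Kurkofka and T.~Planken. A Tutte-type canonical decomposition of 3- and 4-connected graphs. arXiv:2504.00760.

\bibitem{LPPS} D.~Lokshtanov, M.~Pilipczuk, M.~Pilipczuk and S.~Saurabh. Fixed-parameter tractability of Graph Isomorphism in graphs with an excluded minor. arXiv:2210.14638.

\bibitem{OSW} J.~Oxley, C.~Semple and G.~Whittle. The structure of the 3-separations of 3-connected matroids. \emph{J. Combin. Theory Ser.~B} 92, 2004.

\bibitem{GMII} N.~Robertson and P.\,D.~Seymour. Graph minors. II. Algorithmic aspects of tree-width. \emph{J. Algorithms} 7, 1986.

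\bibitem{GMX} N.~Robertson and P.\,D.~Seymour. Graph minors. X. Obstructions to tree-decomposition. \emph{J. Combin. Theory Ser.~B} 52, 1991.

\bibitem{TT} R.~Tessera and M.~Tointon. Sharp relations between volume growth, isoperimetry and escape probability in vertex-transitive graphs. arXiv:2001.01467.

\bibitem{Thomas} R.~Thomas. A Menger-like property of tree-width: the finite case. \emph{J. Combin. Theory Ser.~B} 48, 1990.

\bibitem{Tutte} W.\,T.~Tutte. \emph{Connectivity in Graphs}. University of Toronto Press, 1966.

\bibitem{Watkins} M.\,E.~Watkins. Connectivity of transitive graphs. \emph{J. Combin. Theory} 8, 1970.

\end{thebibliography}

\end{document}
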